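\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Gn}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Be}{\mathfrak B}
\newcommand{\mc}{\mathcal}
\newcommand{\st}{\operatorname{st}}
\newcommand{\mk}{\operatorname{mk}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Lower-tail large deviations for all subgraph counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

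\begin{abstract}
Let $X_H$ be the number of copies of a fixed graph $H$ in $\Gn(n,p)$. We find the first-order asymptotics of $\log\Pr[X_H\le z\E X_H]$ for every $H$, every fixed $z\in[0,1)$, and every $p=o(1)$ for which this probability tends to zero. The answer is the value of a variational problem that does not involve $n$. For $\Gn(n,p)$, this removes the assumption that $H$ is strictly $2$-balanced from a recent theorem of Kwan and Pham, and closes the gap between the Poisson and mean-field regimes for general $H$. Outside finitely many orders of magnitude of $p$, the problem reduces to a mean-field problem in which weights sit on the least numerous subgraphs of $H$. We also give a formula for the probability that $\Gn(n,\beta/\sqrt n)$ is diamond-free.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{diamond} is a pair of triangles with a common edge. How likely is $\Gn(n,\beta/\sqrt n)$ to be diamond-free? Kwan and Pham~\cite{KP} recently answered the corresponding question for triangles, and gave a variational formula for every strictly $2$-balanced graph. The diamond lies outside their theorem. At this density edges, triangles and diamonds are about equally numerous, so a graph can avoid diamonds by having fewer edges, by having fewer triangles, or by keeping its triangles apart. The last option is captured neither by edge weights nor by a Poisson law. For general $H$, such interactions can be nested to any depth. In this paper we give one formula that covers all of them.

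\subsection{Background}
Fix a graph $H$ with at least one edge and no isolated vertices, and let $X_H$ count its copies in $\Gn(n,p)$. Put
\[\lambda(J)=n^{v(J)}p^{e(J)},\qquad \Phi=\min\{\lambda(J):J\subseteq H,\ e(J)\ge1\}.\]
For fixed $z\in[0,1)$ and $\Phi\to\infty$, it is known that $\log\Pr[X_H\le z\E X_H]=-\Theta(\Phi)$ when $p$ is bounded away from $1$ \cite{JLR90,JW}. The leading constant has been identified in three situations. Below, $m_2(H)$ is the maximum of $(e(J)-1)/(v(J)-2)$ over subgraphs with at least two edges.
\begin{itemize}
\item If exactly one subgraph of $H$ has $\lambda(J)=O(\Phi)$, the tail is of Poisson type (Janson and Warnke~\cite{JW}, extending \cite{JLR90}).
\item If $p\gg n^{-1/m_2(H)}$, it is given by a mean-field problem over edge weights (Kozma and Samotij~\cite{KS}).
\item If $H$ is strictly $2$-balanced and $p=\Theta(n^{-1/m_2(H)})$, it is given by a problem that combines the previous two (Kwan and Pham~\cite{KP}). Jenssen, Perkins, Potukuchi and Simkin treated part of this range in~\cite{JPPS1}, and independently proved the case $z=0$ in~\cite{JPPS2}.
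\end{itemize}
See \cite{Chin,HL} for recent progress on solving the mean-field problem. Kwan and Pham ask how to bridge the gap between the Poisson and mean-field regimes for general $H$. This is the question we answer.

\subsection{The general theorem}
Throughout, we assume that $p\to0$, that $\Phi\to\infty$, and that
\[c(J)=\lim_{n\to\infty}\lambda(J)/\Phi\in[0,\infty]\]
exists for every graph $J$. These limits exist if $p=\beta n^{-\alpha}$, and they always exist along a subsequence. The first two assumptions lose little: constant $p<1$ is covered by~\cite{KS}, and the probability does not tend to zero if $\Phi$ is bounded.

\begin{definition}
A graph is \emph{admissible} if $c(J)>0$ for each of its subgraphs $J$ with an edge. An admissible graph $P$ is \emph{critical} if $0<c(P)<\infty$. (So a single vertex is critical when $\Phi=\Theta(n)$. No other critical graph has an isolated vertex.)
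\begin{itemize}
\item Two critical graphs \emph{meet} if they share an edge, or if they share a vertex and $\Phi=O(n)$.
\item The \emph{cores} of an admissible graph are its maximal critical subgraphs. We write $M_1,\dots,M_s$ for the cores of $H$.
\item The \emph{sites} of a critical graph $F$ are its maximal proper critical subgraphs, and $j(F)$ is their number. We call $F$ \emph{irreducible} if no two of its sites meet.
\item A \emph{piece} is a graph isomorphic to a critical subgraph of $H$. For a piece $P$ in a graph $G$, let $\st_G(P)$ be the union of all pieces of $G$ that contain $P$.
\end{itemize}
\end{definition}

In the diamond example the pieces are edges, triangles and diamonds. Edges and triangles are irreducible, and the sites of a triangle are its three edges.

Our variational problem lives on the complete graph $K_k$, whose vertices we regard as colours. Put $a(J)=c(J)k^{-v(J)}$. For irreducible $F$, put $b(F)=a(F)/\prod_Ba(B)$, where $B$ ranges over the sites of $F$.

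\begin{definition}
A \emph{star} is a pair $(P,\tau)$, where $\tau\subseteq K_k$ is critical, $P$ is a piece in $\tau$, and $\st_\tau(P)=\tau$. A \emph{$k$-profile} assigns a weight $y(P,\tau)\ge0$ to each star, subject to two conditions. First, for all pieces $P\subseteq Q$ and all stars $(Q,\theta)$,
\begin{equation}\label{eq:cons}
y(Q,\theta)=\sum_{\tau\supseteq Q:\ \st_\tau(Q)=\theta}y(P,\tau).
\end{equation}
Second, writing $y(P)=\sum_\tau y(P,\tau)$ and $\rho(P)=y(P)/a(P)$, we have $\rho(P)=1$ if $P$ is a single vertex. Define
\begin{align*}
\Be(y)&=\sum_F\Big(a(F)\prod_B\rho(B)-y(F)\log b(F)+(1-j(F))\sum_\tau y(F,\tau)\big(\log y(F,\tau)-1\big)\Big),\\
t(y)&=k^{-v(H)}\sum_{\phi:V(H)\to[k]}\ \prod_{i=1}^s\rho(\phi(M_i)).
\end{align*}
Here $F$ ranges over the irreducible pieces in $K_k$ and $B$ over the sites of $F$. We set $\rho(\phi(M_i))=0$ if $\phi$ is not injective on $M_i$.
\end{definition}

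One should picture a $k$-coloured graph in which about $y(P,\tau)\Phi$ pieces have colour pattern $P$ and a star with colour pattern $\tau$. Then $\Be(y)\Phi$ is the cost of these statistics, and $t(y)$ is the resulting value of $X_H/\E X_H$.

\begin{theorem}\label{thm:main}
Let $H$ be any graph as above. Suppose $L\ge0$ and $L/\E X_H\to z\in[0,1)$. Then
\[\log\Pr[X_H\le L]=-(\Psi(z)+o(1))\Phi,\]
where
\[\Psi(z)=\liminf_{k\to\infty}\ \inf\{\Be(y):y\text{ is a $k$-profile with }t(y)\le z\}\in(0,\infty).\]
\end{theorem}

In particular, $\Phi^{-1}\log\Pr[X_H\le z\E X_H]$ converges for every $H$ and every $p=\beta n^{-\alpha}=o(1)$ with $\Phi\to\infty$. The functional $\Be$ is of Bethe type. It is an analogue, for nested critical subgraphs, of the entropy that Bordenave and Caputo~\cite{BC} found for neighbourhoods in $\Gn(n,\beta/n)$.

\subsection{Special cases}
For most $p$, no piece contains another and the formula becomes much simpler. Let $g(u)=u\log u-u+1$. Let $A_H$ be the finite set of ratios $(v(J)-v(J'))/(e(J)-e(J'))$, over subgraphs $J,J'\subseteq H$ with $e(J)\ne e(J')$.

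\begin{corollary}\label{cor:generic}
In the setting of Theorem~\ref{thm:main}, suppose that $pn^\alpha$ tends to $0$ or $\infty$ for each $\alpha\in A_H$. Then
\[\log\Pr[X_H\le L]=-(1+o(1))\inf\bigg\{\sum_F\E X_F\int g(w_F)\ :\ \int_{[0,1]^{V(H)}}\prod_{i=1}^sw_{M_i}(x_{V(M_i)})\,dx\le z\bigg\}.\]
Here $F$ ranges over the isomorphism classes of the $M_i$, and each $w_F:[0,1]^{V(F)}\to[0,1]$ is measurable and invariant under the automorphisms of $F$.
\end{corollary}

This is the problem of~\cite{KS} when the $M_i$ are edges, and it gives the Poisson tail of~\cite{JW} when $s=1$. Other cases behave differently. For example, let $H$ consist of two diamonds, with a degree-$3$ vertex of one identified with a degree-$2$ vertex of the other. For $n^{-3/5}\ll p\ll n^{-1/2}$ we will see that
\begin{equation}\label{eq:example}
\log\Pr[X_H=0]=-\big(\tfrac{15}{16}+o(1)\big)\E X_{\mathrm{diamond}}.
\end{equation}
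We can also answer our opening question.

\begin{corollary}\label{cor:diamond}
For fixed $\beta>0$ and $p=\beta/\sqrt n$, the logarithm of the probability that $\Gn(n,p)$ is diamond-free is
\[-(1+o(1))\,p\binom n2\inf_{U,T}\bigg(\int g(U)+\frac{\beta^2}3\int(T\log T-T)+\frac{\beta^2}3\int W(x_1,x_2)W(x_1,x_3)W(x_2,x_3)\bigg).\]
Here $U$ and $T$ are bounded symmetric nonnegative measurable functions on $[0,1]^2$ and $[0,1]^3$, and $W(x_1,x_2)=U(x_1,x_2)+\beta^2\int T(x_1,x_2,x_3)\,dx_3$.
\end{corollary}

\subsection{Further directions}
We do not solve the variational problem in general. We also treat $\Gn(n,m)$ only in part. Put $p=m/\binom n2$. If $\Phi=o(m)$, then Theorem~\ref{thm:main} holds for $\Gn(n,m)$ as well. To see this, let $\delta\to0$ with $\Phi=o(\delta^2m)$. For a decreasing event $\mc A$, Chernoff's bound gives
\[\Pr_{(1+\delta)p}[\mc A]-e^{-\Omega(\delta^2m)}\le\Pr_m[\mc A]\le2\Pr_{(1-\delta)p}[\mc A].\]
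The case $\Phi=\Theta(m)$ of $\Gn(n,m)$, which \cite{KP} handles for strictly $2$-balanced $H$, is left open here for general $H$.

\subsection{Organisation of the paper}
After an overview in Section~\ref{sec:overview}, we study critical graphs in Section~\ref{sec:critical} and prove a counting lemma in Section~\ref{sec:counting}. Section~\ref{sec:ports} sets up the exposure process used for both bounds. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and its consequences in Section~\ref{sec:special}.

\subsection{Notation}
We write ``whp'' for ``with probability $1-o(1)$''. Implicit constants may depend on $H$ and on the limits $c(J)$. The graph $N-e$ has the same vertex set as $N$. We will often use the identity $\lambda(P\cup Q)\lambda(P\cap Q)=\lambda(P)\lambda(Q)$ without comment.

\section{Overview of proof ideas}\label{sec:overview}
We colour the vertices with $k$ colours, and expose the graph in rounds, one pair of colours at a time. As in~\cite{KP}, the number of choices for the next edge is governed by counts of critical graphs with one edge deleted. These graphs are far more numerous than $\Phi$, so their counts can be predicted.

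For general $H$ there are two new difficulties. The first is that the prediction depends on how the cores of such a graph are distributed, and not only on how the edges are distributed. We therefore prove a counting lemma for arbitrary sets of copies of cores. Its proof combines the dual functions and sampling of Conlon and Gowers~\cite{CG} with the densification idea of Conlon, Fox and Zhao~\cite{CFZ}. See~\cite{ABLM} for a general transference principle for random sets.

The second difficulty is that a new edge changes the stars of old pieces. We handle this by marking each piece, at the moment it appears, with the colour pattern of its \emph{final} star. A mark makes promises about later rounds, which we call \emph{ports}. Each round then becomes a perfect matching problem, in which the new edges must fill every port once and create no other pieces. We bound the number of matchings from above by the entropy method of Radhakrishnan~\cite{Rad} and Linial and Luria~\cite{LL}, and from below by a R\"odl nibble~\cite{Rod}. The two counts agree, and their logarithms add up to $-\Be(y)\Phi$.

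\section{Critical graphs}\label{sec:critical}
The arguments in this section are in the spirit of the calculus of extensions of Shelah and Spencer~\cite{SS}.

\begin{lemma}\label{lem:lattice}
Let $P,Q$ be critical subgraphs of an admissible graph.
\begin{enumerate}
\item If $P$ and $Q$ meet, then $P\cup Q$ and $P\cap Q$ are critical.
\item If they do not meet, then they share at most one vertex and $P\cup Q$ is not critical.
\item If a critical graph $R\subseteq P\cup Q$ lies in neither $P$ nor $Q$, then $R\cap P$ and $R\cap Q$ are critical and meet. In particular, $R$ is not irreducible.
\end{enumerate}
Also, \textup{(4)} if $S,S'$ are admissible and $S\cap S'$ is critical, then $S\cup S'$ is admissible.
\end{lemma}
\begin{proof}
In (1), both $\lambda(P\cup Q)$ and $\lambda(P\cap Q)$ are $\Omega(\Phi)$, and their product is $\Theta(\Phi^2)$. In (2), two common vertices would give $\lambda(P\cup Q)=O(\Phi^2/n^2)=o(\Phi)$, since $\Phi\le n^2p$. So $\lambda(P\cap Q)=o(\Phi)$ and $c(P\cup Q)=\infty$.

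In (3), $R$ has an edge outside $Q$ and an edge outside $P$, so it meets both. Now apply (1), and then (2) to the graphs $R\cap P$ and $R\cap Q$, whose union is $R$. If $R$ were irreducible, these two graphs would lie in a single site.

In (4), let $B=S\cap S'$, and let $J\subseteq S\cup S'$ have an edge in $S$, say. Then $\lambda(J)=\lambda(J\cap S)\lambda((J\cap S')\cup B)/\lambda(B)=\Omega(\Phi)$.
\end{proof}

Thus distinct cores do not meet, and a reducible critical graph is the union of two sites that meet. By (3), every irreducible subgraph of a star is a piece. An edge of an admissible graph is \emph{free} if it lies in no core.

\begin{lemma}\label{lem:edge}
Let $e$ be an edge of a critical graph $N$.
\begin{enumerate}
\item There is a smallest critical subgraph $F_0\ni e$. It is the only irreducible subgraph that contains $e$ and has no site containing $e$.
\item For each core $C$ of $N-e$, there is a smallest critical subgraph $F\ni e$ that meets $C$. It is irreducible, and $B=F\cap C$ is one of its sites. The map $C\mapsto(F,B)$ is a bijection onto the pairs consisting of an irreducible $F\ni e$ and a site $B\not\ni e$ of $F$.
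\item $a(N)/\prod_Ca(C)=\prod_{F\ni e}b(F)$, where $C$ ranges over the cores of $N-e$ and $F$ over irreducible subgraphs.
\item Suppose $F$ is irreducible and $F\cap N$ is a site of $F$ containing $e$. Then the cores of $(N\cup F)-e$ are those of $N-e$ together with the other sites of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The critical subgraphs containing $e$ are closed under intersection. The smallest has no site containing $e$, so it is not a union of two sites. Every other one has a site containing $F_0$.

(2) If $P,Q\ni e$ meet $C$, then $C\cup(P\cap Q)=(C\cup P)\cap(C\cup Q)$ is critical. So $P\cap Q$ meets $C$, and $F$ exists. A site of $F$ that meets $C$ avoids $e$, and hence lies in $C$. Therefore $B=F\cap C$ is the only such site. Any site meeting $B$ also meets $C$, so no other site meets $B$. A union of two meeting sites would thus miss $C$, and so $F$ is irreducible.

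Conversely, let $(F',B')$ be a pair as in the statement, and let $C\supseteq B'$ be a core. Then $F'\cap C=B'$ and $F\subseteq F'$. If $F\ne F'$, then the site of $F'$ containing $F$ meets $B'$ and contains $e$, which is impossible.

(3) We have $a(P)=\prod_{F\subseteq P}b(F)$ for every critical $P$, by induction. For irreducible $P$ this follows from the definition of $b$. For a union of two meeting sites it follows from Lemma~\ref{lem:lattice}(3). Finally, each irreducible subgraph avoiding $e$ lies in exactly one core of $N-e$.

(4) Suppose a critical $R\subseteq(N\cup F)-e$ lies in neither $N$ nor $F$. By Lemma~\ref{lem:lattice}(3), $R\cap F$ is a proper critical subgraph of $F$ that meets the site $F\cap N$. So it lies in that site, and $R\subseteq N$, a contradiction.
\end{proof}

\section{A counting lemma}\label{sec:counting}
We use three standard results, in addition to Harris' inequality.
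\begin{itemize}
\item \emph{Janson's inequality}~\cite[Theorem~2.14]{JLR}. Let $Y$ count the members of an indexed family of sets that lie in a random set with independent elements. Let $\Delta$ be the expected number of ordered pairs of intersecting members that both do so, including the diagonal. Then $\Pr[Y\le\E Y-u]\le\exp(-u^2/(2\Delta))$ for $u\ge0$.
\item \emph{The dense model theorem}~\cite{Gow,RTTV}. For each $\eps>0$ there is $\delta>0$ with the following property. Let $\mc F$ be a family of subsets of a finite set, containing the whole set and closed under intersection. Suppose $|\E(\nu-1)\one_A|\le\delta$ for all $A\in\mc F$, and $0\le f\le\nu$. Then some $w$ with $0\le w\le1$ has $|\E(f-w)\one_A|\le\eps$ for all $A\in\mc F$.
\item \emph{The weak hypergraph regularity lemma}~\cite{Chu}, stated in Section~\ref{sec:upper}.
\end{itemize}

Let $\Gamma\sim\Gn(n,p)$ and $\Gamma^+\sim\Gn(n,p^+)$, with $p^+=O(p)$, be coupled independently over pairs so that $\Gamma\subseteq\Gamma^+$. Let $\kappa\to\infty$ so slowly that $\kappa\Phi=o(\lambda(J))$ for each $J$ with $c(J)=\infty$. A graph $G$ is \emph{close} if $G\subseteq\Gamma^+$ and $|G\triangle\Gamma|\le\kappa\Phi$.

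A \emph{box} in $[n]^U$ is a product of subsets of $[n]$. Put $\|f\|=\max_A|\E f\one_A|$, with the maximum over boxes and the average over $[n]^U$. Let $\mc R$ be a set of embeddings of a critical graph $C$ into $\Gamma^+$. A \emph{model} for $\mc R$ is a function $w$ with
\[0\le w\le(p^+/p)^{e(C)},\qquad\|p^{-e(C)}\one_{\mc R}-w\|=o(1).\]
When $\Phi=O(n)$ we change these definitions slightly. We fix in advance a partition of $[n]$ into boundedly many classes of equal size. We allow only boxes whose sides are classes, and we require models to be constant on each box. In both cases there are $e^{o(\Phi)}$ boxes.

Suppose $w_i,w_i'$ take values in $[0,1]$ and depend on sets of coordinates which pairwise share at most one element. Replacing one factor at a time gives
\begin{equation}\label{eq:dense}
\Big|\E\one_A\prod_iw_i-\E\one_A\prod_iw_i'\Big|\le\sum_i\|w_i-w_i'\|.
\end{equation}
(When $\Phi=O(n)$, we only need this for disjoint sets of coordinates.)

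\begin{lemma}\label{lem:count}
Let $S$ be admissible, with cores $C_1,\dots,C_j$. Whp the following hold, with uniform error terms. Every set of embeddings of $C_i$ into $\Gamma^+$ has a model. If $G$ is close, $A$ is a box, and each $\mc R_i$ is a set of embeddings of $C_i$ into $G$ with model $w_i$, then the number of embeddings $x\in A$ of $S$ into $G$ whose restrictions lie in the $\mc R_i$ is
\[\lambda(S)\Big(\E\one_A\prod_iw_i+o(1)\Big).\]
\end{lemma}
\begin{proof}
Let $\nu_i$ be the indicator of the embeddings of $C_i$ into $\Gamma^+$, divided by $(p^+)^{e(C_i)}$. Let $\nu_0$ indicate that all free edges of $S$ are mapped into $\Gamma$, normalised in the same way using $p$. By Chebyshev's inequality, whp $\E\nu_i=1+o(1)$ for all $i\ge0$.

For $i\ge1$ and a fixed set $\mc B$, Janson's inequality shows that $\E(\nu_i-1)\one_{\mc B}\ge-\eps/2$ fails with probability $e^{-\Omega_\eps(\Phi)}$. Applying this also to complements, we get $c_\eps>0$ such that:
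\begin{equation}\label{eq:union}
\text{for any $e^{c_\eps\Phi}$ sets $\mc B$ independent of $\nu_i$, whp all satisfy }|\E(\nu_i-1)\one_{\mc B}|\le\eps.
\end{equation}
So $\|\nu_i-1\|=o(1)$, and models exist by the dense model theorem (or by averaging, if $\Phi=O(n)$).

\step{Step 1: Reductions.}
Let $\lambda_*$ be the minimum of $\lambda(J)$ over subgraphs $J\subseteq S$ containing a free edge. Then $\kappa\Phi=o(\lambda_*)$. The expected number of pairs of embeddings of $S$ into $\Gamma^+$ that agree on some free edge is $O(\lambda(S)^2/\lambda_*)$. By Cauchy--Schwarz, whp any $\kappa\Phi$ pairs of vertices carry a free edge of only $o(\lambda(S))$ embeddings. So we may test the free edges in $\Gamma$ instead of $G$.

Next, fix a partition of $[n]$ into many equal parts. Only a small fraction of embeddings send two vertices to the same part. So we may restrict the vertices of $S$ to distinct fixed parts, and take all averages and norms over these parts. Now the $\nu_i$ are independent. (If $\Phi=O(n)$, we use the mean over the chosen parts as a model, and the product of these parts as the only box. The cores are vertex-disjoint, so averaging over the choice of parts gives the product of the original means.)

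We prove the following by induction on $|I|$, for $I\subseteq[j]$. Single-vertex cores have $\nu_i=1$ and need never be put in $I$.
\begin{quote}
For each $\eps>0$ there is $\delta>0$ such that whp the following holds. Suppose $0\le f_i\le\nu_i$ for $i\in I$, and $0\le f_i\le1$ for $i\notin I$. Suppose $0\le w_i\le1$ and $\|f_i-w_i\|\le\delta$. Then $|\E\one_A\nu_0\prod f_i-\E\one_A\prod w_i|\le\eps$ for every box $A$.
\end{quote}

Both parts of the induction use random sampling. Let $\Gamma'$ be an independent copy of $\Gamma^+$, and fix $\xi\in(0,1]$. For $i\in I$, keep each embedding of $C_i$ into $\Gamma^+$ with probability $\xi f_i/\nu_i$. For $i\notin I$, keep each embedding into $\Gamma'$ with probability $\xi f_i$. Let $f_i'$ be the indicator of the kept set, divided by $\xi(p^+)^{e(C_i)}$. The $f_i'$ are independent unbiased estimates of the $f_i$.

To bound variances, consider pairs of maps that agree exactly on $U\subseteq V(S)$. They form an $O(n^{-|U|})$ fraction of all pairs, and their shared edges gain a factor of $O(p^{-e(S[U])})$. So they contribute $O_\xi(1/\lambda(S[U]))$ in expectation. We may replace each $f_i$ by its upper bound in this calculation, so by Markov's inequality the variance bounds below hold whp for all $f_i$ at once.

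\step{Step 2: The case $I=\emptyset$.}
By \eqref{eq:dense}, it suffices to show that $\E\one_A(\nu_0-1)\prod f_i=o(1)$. Take $\xi=1$. Only nonempty $U$ contribute to the variance, so sampling changes this quantity by $o(1)$ with probability $1-o(1)$.

Given a typical $\Gamma'$, there are $e^{O(\Phi)}$ possibilities for $A$ and the $f_i'$. For each, apply Janson's inequality to the free edges in $\Gamma$. The normalised value of $\Delta$ is at most a quantity with mean $O(1/\lambda_*)=o(1/\Phi)$, so we can afford a union bound. Hence whp $\E\one_A(\nu_0-1)\prod f_i'\ge-o(1)$ in all cases, and so the same holds for the $f_i$.

For the reverse inequality, replace some of the $f_i$ by $1-f_i$ and some sides of $A$ by their complements, in all possible ways. The resulting quantities sum to $\E\nu_0-1=o(1)$.

\step{Step 3: The induction step.}
Say $1\in I$. Define functions of the coordinates in $V(C_1)$ by averaging over the other coordinates:
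\[D_f=\E\Big[\one_A\nu_0\prod_{i>1}f_i\,\Big|\,x_{V(C_1)}\Big],\qquad D_w=\E\Big[\one_A\prod_{i>1}w_i\,\Big|\,x_{V(C_1)}\Big].\]
Apply the induction hypothesis with $f_1=w_1$ equal to the indicator of $\{D_f>D_w\}$, and then of its complement. For small $\delta$ this gives $\E|D_f-D_w|\le\eps^2$. We must transfer this to the measure $\nu_1$.

Let $D'$ be obtained from $D_f$ by sampling. Two maps agreeing only on $V(C_1)$ are uncorrelated. Since $C_1$ is a core, every $U\supsetneq V(C_1)$ has $\lambda(C_1)/\lambda(S[U])=o(1)$. Hence $\E(1+\nu_1)(D'-D_f)^2=o(1)$ with probability $1-o(1)$. In the same way we approximate $D_w$ by a sampled function $D''$.

Typical samples consist of $O(\xi\Phi)$ out of $O(\Phi)$ embeddings. So $D'$ and $D''$ lie in a family of $e^{O(\xi\log(2/\xi))\Phi}$ functions, and this family is independent of $\nu_1$. For small $\xi$ we can therefore apply \eqref{eq:union} to all the sets $\{|D'-D''|>\eps\}$. Our set has measure at most $2\eps$, so its $\nu_1$-measure is at most $3\eps$. It follows that $\E\nu_1\min(|D_f-D_w|,1)\le4\eps+o(1)$.

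Let $D_*\ge D_f$ be the function obtained by taking each $f_i$ and $A$ as large as possible. The same variance calculation gives $\E\nu_1|D_*-1|=o(1)$. Therefore $\E f_1|D_f-D_w|\le4\eps+o(1)$. Finally, $|\E(f_1-w_1)D_w|\le\delta$ by \eqref{eq:dense}. Rescaling $\eps$ completes the induction.
\end{proof}

From now on we call $(\Gamma,\Gamma^+)$ \emph{typical} if the whp events that we invoke hold.

\section{Marks and ports}\label{sec:ports}
A \emph{$k$-colouring} is a partition of $[n]$ into $k$ classes of size $(1+o(1))n/k$. A subgraph is \emph{rainbow} if its vertices have distinct colours. We write $\hat J$ for a rainbow subgraph whose colours form the \emph{pattern} $J\subseteq K_k$, and call it a \emph{copy} of $J$. A \emph{cell} is a box whose sides are colour classes. The copies of $J$ lie in one cell, and from now on we average over that cell.

Order the edges of $K_k$, and call them \emph{rounds} $1,\dots,T$. Let $G^t$ consist of the edges of $G$ whose colours belong to the first $t$ rounds. A rainbow graph has at most one edge in each round. If $(P,\tau)$ is a star and $P$ lies in the first $t$ rounds, let $\tau^t$ be the union of the pieces of $\tau$ that contain $P$ and lie in the first $t$ rounds.

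\begin{definition}
A \emph{marking} assigns to each rainbow piece $\hat P$ a graph $\mk(\hat P)$ such that $(P,\mk(\hat P))$ is a star. It is \emph{sound} if, for all rainbow pieces $\hat P\subseteq\hat Q$, we have $Q\subseteq\mk(\hat P)$ and $\mk(\hat Q)=\st_{\mk(\hat P)}(Q)$, and $\hat Q$ is the only copy of $Q$ containing $\hat P$.
\end{definition}

A \emph{type} is a star $\sigma=(F_0,\tau)$ such that $F_0$ is irreducible and has a last edge $e$ lying in none of its sites. Let $t$ be the round of $e$, and put $N=N_\sigma=\tau^t$. Let $C_1,\dots,C_r$ be the cores of $N-e$, with associated pairs $(F_i,B_i)$ as in Lemma~\ref{lem:edge}(2). Put $\theta_i=\st_\tau(F_i)$, and call $\ell_i=(F_i,B_i,\theta_i)$ the $i$th \emph{label} of $\sigma$.

The graph $N$ is a union of pieces through $e$, and any of these that meets $C_i$ contains $F_i$. So $C_i$ is a union of pieces containing $B_i$, and it is the core of $\theta_i^t-e$ containing $B_i$. In particular it depends only on $\ell_i$.

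\begin{definition}
Let $G^{t-1}$ be soundly marked, and let $\sigma$ be a type of round $t$.
\begin{itemize}
\item A \emph{port} with label $\ell_i$ is a copy $\hat C_i$ in $G^{t-1}$ such that $F_i\subseteq\mk(\hat B_i)$ and $\st_{\mk(\hat B_i)}(F_i)=\theta_i$. By soundness, a port and its label are determined by $\hat B_i$ and $F_i$.
\item A pair $\hat e$ of round $t$ is \emph{neutral} if no rainbow piece of $G^{t-1}+\hat e$ contains it.
\item It is \emph{$\sigma$-compatible} if $G^{t-1}+\hat e$ has a copy $\hat N\ni\hat e$ that contains every rainbow piece through $\hat e$, and each $\hat C_i$ is a port with label $\ell_i$. We say that $\hat e$ \emph{uses} these ports.
\item A \emph{legal round} adds some neutral pairs and some compatible pairs, each of the latter with a chosen type, so that no port is used twice. A new piece $\hat Q$ created by a pair of type $(F_0,\tau)$ is marked $\st_\tau(Q)$.
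\end{itemize}
\end{definition}

\begin{lemma}\label{lem:sound}
A legal round preserves soundness.
\end{lemma}
\begin{proof}
Let $\hat P\subseteq\hat Q$, where $\hat Q$ contains a new edge $\hat e$. If $\hat e\in\hat P$, then every rainbow piece containing $\hat P$ lies in $\hat N$, and the conditions are immediate.

Otherwise $\hat P\subseteq\hat C_i$ for some $i$, so $Q\supseteq F_i$. The old piece $\hat R=\hat Q\cap\hat C_i$ contains both $\hat P$ and $\hat B_i$. Since $R\subseteq Q\subseteq\theta_i\subseteq\mk(\hat B_i)$, we have $Q\subseteq\mk(\hat R)\subseteq\mk(\hat P)$. The star of $Q$ is the same in each of $\tau$, $\theta_i$, $\mk(\hat B_i)$, $\mk(\hat R)$ and $\mk(\hat P)$. Any copy of $Q$ containing $\hat P$ also contains $\hat R$, by soundness. So its new edge uses the port given by $\hat B_i$ and $F_i$. That edge is $\hat e$, and the copy is $\hat Q$.
\end{proof}

Call $G$ \emph{tidy} if all its subgraphs on at most $2v(H)$ vertices are admissible, and every $\st_G(\hat P)$ is rainbow and admissible. In a tidy graph, mark each piece with the pattern of $\st_G(\hat P)$. This marking is sound, every round is legal, and every port is used exactly once.

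We now count compatible pairs. For each piece $B$ in the first $t-1$ rounds, let $w_B$ be a model for the set of all its copies. For $x$ in the cell of $N$, put
\[\mu_\sigma(x)=\sum_{(F,B)}\frac{a(F)}{a(B)}\,\E\Big[\prod_{B'\ne B}w_{B'}\,\Big|\,x_{V(B)}\Big].\]
The sum is over irreducible pieces $F\subseteq K_k$ with last edge $e$ and with a site $B$ such that $e\in B\subseteq N$. The product is over the other sites of $F$. The coordinates of $F$ outside $B$ are averaged afresh, even if their colours also occur in $N$.

Call a pair $\hat e$ \emph{ordinary} if it lies in no subgraph $J$ of $\Gamma^++\hat e$ with $c(J)=0$ and $v(J)\le2k$. By Markov's inequality, whp all but $o(\Phi/p)$ pairs are ordinary. If $\hat e$ is ordinary, then any two rainbow critical graphs in $\Gamma^++\hat e$ that meet, with $\hat e$ in their union, have a critical intersection.

\begin{lemma}\label{lem:avail}
Suppose that $(\Gamma,\Gamma^+)$ is typical, $G$ is close, and $G^{t-1}$ is soundly marked.
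\begin{enumerate}
\item Let $\mc R_i$ be a set of ports with label $\ell_i$, with model $w_i$. The number of $\sigma$-compatible pairs whose ports lie in the sets $\mc R_i$ is
\[\frac\Phi p\Big(a(N)\,\E\Big[e^{-\mu_\sigma(x)}\prod_iw_i\Big]+o(1)\Big).\]
\item The number of non-neutral pairs in round $t$ is $(\Phi/p)(\sum_Fa(F)\,\E\prod_Bw_B+o(1))$. The sum is over irreducible pieces whose last edge is in round $t$ and lies in no site.
\item An ordinary compatible pair has at most one port in common with any other compatible pair that belongs to $\Gamma^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S\ni e$ be a fixed critical graph. The expected number of pairs of embeddings of $S-e$ that agree on the ends of $e$ is $O(\Phi/p)$. By Cauchy--Schwarz, only $o(\Phi/p)$ embeddings send $e$ to a pair that is not ordinary. So we may assume throughout that $\hat e$ is ordinary.

A non-neutral pair then lies in a unique minimal rainbow piece, so (2) follows from Lemmas~\ref{lem:edge}(1) and~\ref{lem:count}. For (3), the intersection of the two copies $\hat N$, $\hat N'$ would be a critical subgraph of $\hat N-\hat e$ containing two of its cores, which is impossible.

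For (1), consider a copy $\hat N\ni\hat e$ whose cores $\hat C_i$ lie in the sets $\mc R_i$. An \emph{intruder} is an irreducible rainbow piece $\hat F\ni\hat e$ in $G^{t-1}+\hat e$ such that $\hat F\cap\hat N$ is a site of $\hat F$. We claim that if some rainbow piece through $\hat e$ is not in $\hat N$, then a minimal such piece $\hat Q$ is an intruder.

Indeed, $\hat P=\hat Q\cap\hat N$ is the only site of $\hat Q$ containing $\hat e$. Suppose $\hat Q$ is reducible. Then $\hat Q=\hat P\cup\hat Y$ for a site $\hat Y\not\ni\hat e$ that meets $\hat P$. The graph $\hat P\cap\hat Y$ lies in some $\hat C_i$. So $F_i\subseteq P\subseteq\theta_i$, and $\hat R=(\hat P\cap\hat C_i)\cup\hat Y$ is an old piece containing $\hat B_i$. By soundness, $Q=P\cup R\subseteq\mk(\hat B_i)$. Hence $Q\subseteq\theta_i$, and so $Q\subseteq N$. Thus $\hat N$ contains a copy of $R$ through $\hat B_i$, which must be $\hat R$. This gives $\hat Q\subseteq\hat N$, a contradiction.

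So we must count the copies $\hat N$ with no intruder. The intersection of two intruders is critical and contains $\hat e$, so it lies in $\hat N$. Therefore ordered $h$-tuples of distinct intruders correspond to embeddings of the graphs obtained from $N$ by gluing on $h$ irreducible pieces, disjointly outside $N$, and deleting $e$. These graphs are admissible, and their cores are given by Lemma~\ref{lem:edge}(4). By Lemma~\ref{lem:count}, the total number of $h$-tuples is
\[\frac\Phi p\Big(a(N)\,\E\Big[\mu_\sigma(x)^h\prod_iw_i\Big]+o(1)\Big).\]
Since $\mu_\sigma$ is bounded, the Bonferroni inequalities give (1).
\end{proof}

Finally, we split $\Be$ into contributions from the rounds. For a profile $y$, let $\bar\mu_\sigma$ be the value of $\mu_\sigma$ when each $w_B$ is the constant $\rho(B)$. Put
\[\Be_0=\sum_{P\text{ a critical vertex}}\ \sum_\tau y(P,\tau)\log\frac{y(P,\tau)}{a(P)},\qquad\Be_1=\sum_Fa(F)\prod_B\rho(B),\]
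where the last sum is over irreducible pieces with a last edge that lies in no site.

\begin{lemma}\label{lem:identity}
For every profile $y$,
\[\Be(y)=\Be_0+\Be_1+\sum_\sigma y(\sigma)\bigg(\log y(\sigma)-1+\bar\mu_\sigma-\log\frac{a(N_\sigma)}{\prod_ia(C_i)}-\sum_i\big(\log y(F_i,\theta_i)-1\big)\bigg).\]
\end{lemma}
\begin{proof}
The single-vertex terms of $\Be$ sum to $\Be_0$. Let $Q$ be a piece with last edge $e$. By \eqref{eq:cons}, the types with last edge $e$ for which $Q\subseteq N_\sigma$ and $\st_\tau(Q)=\theta$ have total weight $y(Q,\theta)$.

It follows that $\sum_\sigma y(\sigma)\bar\mu_\sigma$ is the sum of $a(F)\prod_B\rho(B)$ over those $F$ whose last edge lies in a site. By Lemma~\ref{lem:edge}(3), the terms involving $a(N_\sigma)$ sum to $-\sum_Fy(F)\log b(F)$. Lastly, consider the coefficient of $y(F,\theta)(\log y(F,\theta)-1)$. If the last edge of $F$ lies in no site, then $(F,\theta)$ is a type and gives $j(F)$ labels. Otherwise it is not a type and gives $j(F)-1$ labels. In both cases the coefficient is $1-j(F)$.
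\end{proof}

\section{Upper bounds on lower tails}\label{sec:upper}

\subsection{Preliminaries}
\begin{lemma}\label{lem:harris}
Let $\mc A$ be a decreasing event and $\delta\in(0,1/2)$. Let $Y$ count the members of an indexed family of graphs, each with an edge, that appear in $\Gn(n,p)$.
\begin{enumerate}
\item $\Pr[\mc A,\,Y=0]\ge e^{-2\E Y}\Pr[\mc A]$.
\item $\Pr[X_H\le(1-\delta/2)L]\ge(\delta/2)e^{-O(\delta\Phi)}\Pr[X_H\le L]$.
\item If $\E Y=O(\Phi)$, then $\Pr[Y\le\delta\Phi]\le e^{O(\delta\log(1/\delta))\Phi}\Pr[Y=0]$.
\item If $\Pr[\mc A]\ge e^{-O(\Phi)}$, there is $p'=(1-o(1))p\le p$ such that $\Gn(n,p')$ conditioned on $\mc A$ can be coupled with $\Gamma=\Gamma^+\sim\Gn(n,p')$ so as to be close whp.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Harris' inequality. For (2), fix a critical $J\subseteq H$ with an edge, and a vertex $v\in J$. Let $U$ be a uniformly random set of $\lceil\delta n\rceil$ vertices. By Markov's inequality, for any graph, with probability at least $\delta/2$ at most a $(1-\delta/2)$-fraction of the embeddings of $H$ send $v$ outside $U$. By symmetry we may fix $U$. Now use (1) to forbid all embeddings of $J$ that send $v$ into $U$.

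For (3), write $Y=\sum_JI_J$ and $Z(u)=\E u^Y$, where $0<u\le1$. Two applications of Harris' inequality give
\[\E I_Ju^{Y-I_J}\le\E I_J\cdot\E u^{Y-I_J}\le2\,\E I_J\cdot Z(u).\]
So $Z'\le2\E Y\cdot Z$, and $\delta^{\delta\Phi}\Pr[Y\le\delta\Phi]\le Z(\delta)\le e^{2\delta\E Y}\Pr[Y=0]$.

For (4), let $\psi(q)=-\log\Pr_q[\mc A]$. Then $q(1-q)\psi'(q)=q\binom n2-\E_q[e(G)\mid\mc A]$. By the mean value theorem, this is $O(\sqrt\kappa\,\Phi)$ at some $q=p'\in[(1-\kappa^{-1/2})p,p]$. By Harris' inequality the conditioned graph $G$ is stochastically dominated by $\Gamma$. So there is a coupling with $G\subseteq\Gamma$, and then $\E|\Gamma\setminus G|=o(\kappa\Phi)$.
\end{proof}

Replacing $p$ by $p'$ does not change the limits $c(J)$, and can only increase $\Pr[\mc A]$.

For a function $w$ on a cell, let $\disc(w)=\|w-\E w\|$, with all averages taken over that cell. The regularity lemma~\cite{Chu} says the following. Given $\eps'>0$, a $k_0$-colouring, and boundedly many functions $[n]^U\to[0,1]$ with $|U|$ bounded, there is a $k$-colouring refining the given one, with $k$ bounded, such that for each function the average of $\disc$ over the cells is at most $\eps'$. When $\Phi=O(n)$ we do not refine, and all discrepancies are zero. In either case there are $e^{o(\Phi)}$ possible colourings.

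\subsection{The upper bound for a decreasing event}
\begin{proposition}\label{prop:upper}
Let $\mc A$ be a decreasing event with $\Pr[\mc A]\ge e^{-O(\Phi)}$. Fix $\eps>0$ and a $k_0$-colouring. Along a subsequence, there are a $k$-colouring refining it, a $k$-profile $y$ and a graph $G\in\mc A$ such that
\[\log\Pr[\mc A]\le-\big(\Be(y)-\eps-O(1/k_0)\big)\Phi,\]
$G$ has $(y(P)+o(1))\Phi$ copies of each piece $P\subseteq K_k$, and $X_H(G)\ge(t(y)-\eps)\E X_H$.
\end{proposition}
\begin{proof}
We write $K$ for constants that may depend on $k_0$ but not on $k$. Choose $\delta$ small in terms of $\eps$ and $k_0$, and then $\eps'$ small in terms of $\delta$.

\step{Step 1: Fixing the statistics.}
Forbid all subgraphs with an edge, with $c=0$, and with at most $\max(k_0,2v(H))$ vertices. Forbid also all critical subgraphs on at most $2v(H)$ vertices that are not rainbow. By Lemma~\ref{lem:harris}(1), this costs a factor of $e^{-O(\Phi/k_0)}$. Any two vertices of a star lie in the union of two of its pieces. So the remaining graphs are tidy for every refinement of the colouring, and their stars have at most $k_0$ vertices.

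By Lemma~\ref{lem:harris}(4), we may also assume that they are close to a typical $\Gamma=\Gamma^+$. In particular, models take values in $[0,1]$.

For each such graph, take models for the embeddings of each piece. For each isomorphism class of stars $(P,\tau)$ on at most $k_0$ vertices, take a model for those embeddings of $\tau$ whose image is the star of the image of $P$. Apply the regularity lemma to these models.

Now fix the resulting colouring, the number of pieces with each pattern and mark, and all discrepancies rounded up to multiples of $\eps'$. There are $e^{o(\Phi)}$ possibilities. So some class $\mc G$ of graphs sharing these data satisfies $\Pr[\mc A]\le e^{O(\Phi/k_0)}\Pr[\mc G]$. Along a subsequence, $k$ and the rounded discrepancies are constant, and the counts divided by $\Phi$ converge to a profile $y$. We have $y(P,\tau)\le a(\tau)$. By Lemma~\ref{lem:count} and \eqref{eq:dense}, each $G\in\mc G$ has $X_H(G)=(t(y)+O(\eps'))\E X_H$.

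We bound $\Pr[\mc G]$ by exposing the marked graph round by round. The marks on critical vertices, if there are any, can be chosen in $e^{-(\Be_0+o(1))\Phi}$ ways.

\step{Step 2: Counting compatible pairs.}
Fix a marked graph $G^{t-1}$ arising from some $G\in\mc G$. Let $U_\sigma$ be the number of $\sigma$-compatible pairs. The ports with label $\ell_i$ are in bijection, by restriction, with the stars of $G$ with pattern $(F_i,\theta_i)$. So we get a model for them by averaging the model of these stars over the coordinates outside $C_i$, and multiplying by $a(\theta_i)/a(C_i)$. Put
\[d_\sigma=\sum_i\disc(F_i,\theta_i)+\sum_{(F,B)}k^{v(B)-v(F)}\sum_{B'\ne B}\disc(B'),\]
where we use the rounded discrepancies of the corresponding models, and $(F,B)$ ranges as in $\mu_\sigma$. By \eqref{eq:dense}, we have $\E|\mu_\sigma(x)-\bar\mu_\sigma|\le Kd_\sigma+o(1)$. Also $\bar\mu_\sigma\le K$. So Lemma~\ref{lem:avail}(1) and \eqref{eq:dense} give $U_\sigma\le(1+o(1))u_\sigma\Phi/p$, where
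\begin{equation}\label{eq:u}
u_\sigma=a(N)\,e^{-\bar\mu_\sigma}\,(1+K\delta^{-K}d_\sigma)\prod_i\frac{y(F_i,\theta_i)+\delta a(\theta_i)}{a(C_i)}.
\end{equation}

\step{Step 3: Counting matchings.}
Let $\mc M$ be the family of sets of typed non-neutral edges that follow $G^{t-1}$ in round $t$ of some graph in $\mc G$. Each member has the same number $m_\sigma=(y(\sigma)+o(1))\Phi$ of edges of type $\sigma$, and uses each port exactly once. Choose a uniformly random member. Assign its edges of type $\sigma$ to $m_\sigma$ numbered slots, uniformly at random. The result has entropy $\log|\mc M|+\sum_\sigma\log m_\sigma!$.

Give the slots independent uniform times in $[0,1]$, and reveal them in order of time. For a slot $q$ of type $\sigma$, let $Z_q$ count the $\sigma$-compatible pairs none of whose ports is used by an earlier slot. By the chain rule, the entropy is at most $\sum_q\E\log Z_q$.

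Condition on the contents of all slots, and on $q$ having time $u$. Then $\E Z_q\le(1-u)^rU_\sigma+Z_q'$, where $r=r_\sigma$ is the number of labels of $\sigma$. Here $Z_q'$ counts the $\sigma$-compatible pairs that share a port with slot $q$, or share two ports with some slot. By Lemma~\ref{lem:avail}(3), the sum of $Z'_q$ over the slots of type $\sigma$ is at most $rU_\sigma+m_\sigma\cdot o(\Phi/p)$.

Suppose $y(\sigma)>0$. By Jensen's inequality and $\int_0^1\log(1-u)\,du=-1$, these slots contribute at most $m_\sigma(\log(u_\sigma\Phi/p)-r+o(1))$. If $y(\sigma)=0$, the trivial bound $Z_q=O(\Phi/p)$ is enough. With $m=\sum_\sigma m_\sigma$, we obtain
\[\log(p^m|\mc M|)\le\Phi\sum_{\sigma\text{ of round }t}y(\sigma)\big(\log u_\sigma-r_\sigma-\log y(\sigma)+1\big)+o(\Phi).\]

\step{Step 4: Summing over the rounds.}
Let $E_t$ be the set of non-neutral pairs. Summing over the neutral edges, round $t$ contributes a factor of at most $|\mc M|p^m(1-p)^{|E_t|-m}$. By Lemma~\ref{lem:avail}(2) and \eqref{eq:dense}, the last factors multiply over all rounds to at most $e^{-(\Be_1-K\eps')\Phi}$.

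It remains to remove the error terms in \eqref{eq:u}. Since $y(\sigma)\le a(\tau)=c(\tau)k^{-v(\tau)}$, the sum $\sum_\sigma y(\sigma)d_\sigma$ is bounded by $K$ times an average of discrepancies over cells. It is therefore at most $K\eps'$. Also,
\[\sum_\sigma y(\sigma)\sum_i\log\Big(1+\frac{\delta a(\theta_i)}{y(F_i,\theta_i)}\Big)\le K\delta\sum_{(F,\theta):\,v(\theta)\le k_0}a(\theta)\le K\delta.\]
By Lemma~\ref{lem:identity}, $\log\Pr[\mc G]\le-(\Be(y)-K\delta-K\delta^{-K}\eps')\Phi$, as required.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:main}}
It suffices to prove the bound along a subsequence of any given subsequence. The events below have probability at least $e^{-O(\Phi)}$, by Lemma~\ref{lem:harris}(1).

Suppose $z>0$. Apply Proposition~\ref{prop:upper} to $\{X_H\le(1-\delta/2)L\}$, with $\eps<\delta z/2$. The resulting profile has $t(y)\le z$ and $k\ge k_0$. By Lemma~\ref{lem:harris}(2), changing the event costs only $e^{O(\delta\Phi)}$. Now let $\delta\to0$ and $k_0\to\infty$.

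Suppose $z=0$. By Lemma~\ref{lem:harris}(4), we may restrict to graphs with $X_H\le L$ that are close to a typical $\Gamma$. Apply the regularity lemma to models for the embeddings of the $M_i$, with $\eps'$ small in terms of $\delta$. Call a cell for $M_i$ \emph{bad} if the model has mean less than $\delta$, or discrepancy more than $\sqrt{\eps'}$, on that cell. The number $Y$ of embeddings in bad cells is $O(\delta\Phi)$. Every assignment of colours to $V(H)$ gives a bad cell for some $M_i$. Otherwise Lemma~\ref{lem:count} would give $\Omega(\E X_H)>L$ copies of $H$.

Fix the most likely colouring and set of bad cells. By Lemma~\ref{lem:harris}(3),
\[\Pr[X_H\le L]\le e^{O(\delta\log(1/\delta))\Phi}\,\Pr[Y=0].\]
Apply Proposition~\ref{prop:upper} to $\{Y=0\}$, starting from a refinement of this colouring with $k_0$ large. The resulting profile vanishes on all patterns lying in bad cells, so $t(y)=0$. Again let $\delta,\eps\to0$ and $k_0\to\infty$.\qed

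\section{Lower bounds on lower tails}\label{sec:lower}

\subsection{Local rules give constant models}
Fix a $k$-colouring. In this section $\Gamma^+$ is the union of independent \emph{layers} $\Gamma\sim\Gn(n,p)$ and $\Gamma_1,\dots,\Gamma_M\sim\Gn(n,\gamma p)$, where $\gamma$ and $M$ are constants. The \emph{$R$-ball} of a critical subgraph $\hat C$ is the union of all critical subgraphs of $\Gamma^+$ that contain $\hat C$ and have at most $R$ vertices. We record its root $\hat C$, its vertex colours, and the layers of its edges.

\begin{lemma}\label{lem:local}
Suppose $n=o(\Phi)$. Fix $R$, a critical pattern $C$, and a family of isomorphism types of $R$-balls. Whp the copies of $C$ whose balls belong to this family have a constant model.
\end{lemma}
\begin{proof}
For any fixed critical graph, specify a colour for each vertex and a layer for each edge. As in \eqref{eq:union}, whp the number of its embeddings in each box is within $o(\Phi)$ of its expectation. Also, only $o(\Phi)$ copies of a fixed critical graph have an edge in two layers, and any fixed graph with $c=0$ has $o(\Phi)$ copies. We ignore these.

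By Markov's inequality, for large $D$ all but a small fraction of the balls have at most $D$ vertices. A ball is built by adding critical graphs that contain $\hat C$, so by Lemma~\ref{lem:lattice}(4) it is critical unless it has $c=0$. It therefore suffices to treat a single critical type $Z$.

For a copy $\hat Z$, let $Y(\hat Z)$ count the minimal critical graphs on at most $R$ vertices that contain the root and are not contained in $\hat Z$. Then $\hat Z$ is the ball of its root exactly when $Y(\hat Z)=0$. If the union of $\hat Z$ with several such graphs has $c>0$, then it is critical, and by minimality these graphs overlap only inside $\hat Z$.

Now sum the $h$th falling factorial of $Y(\hat Z)$ over the copies whose root lies in a box $A$. Up to $o(\Phi)$, the result is a fixed linear combination of embedding counts of critical graphs. So it equals $(\alpha_h\operatorname{vol}(A)+o(1))\Phi$, where $\operatorname{vol}(A)$ is the relative size of $A$ in the cell and $\alpha_h\le O(1)^{h+1}$. The Bonferroni inequalities complete the proof.
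\end{proof}

\subsection{Realising a profile}
\begin{proposition}\label{prop:lower}
Fix a $k$-profile $y$ and $\eps>0$. With probability at least $e^{-(\Be(y)+\eps)\Phi}$, the graph $\Gn(n,p)$ has at most $(t(y)+\eps)\E X_H$ rainbow copies of $H$, and has no copy of a piece $P\subseteq K_k$ with $y(P)=0$.
\end{proposition}
\begin{proof}
Choose constants $\eta_T,\eta_{T-1},\dots,\eta_1,\gamma$ in this order, each sufficiently small in terms of the previous ones and of $k,y,\eps$. Put $\eta_0=\gamma$. Let $M=\lceil K/\gamma\rceil$, where $K$ is large in terms of $\eta_1$. Then $p^+/p$ is bounded independently of $\gamma$. Implicit constants may depend on $k$ and $y$, and we show any dependence on the $\eta_t$ by a subscript.

\step{Step 1: The process.}
If vertices are critical, mark them uniformly at random, subject to giving each star $(P,\tau)$ in the support of $y$ a prescribed number $(y(P,\tau)+o(1))\Phi$ of vertices and using no other marks.

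In round $t$, add the neutral pairs that lie in $\Gamma$. Then take the types $\sigma$ of this round with $y(\sigma)>0$ one by one. For each, perform \emph{batches} until at least $(1-\eta_t)y(\sigma)\Phi$ edges of type $\sigma$ have been added.

In a batch, a pair is \emph{available} if it is $\sigma$-compatible, has not been added, and none of its ports has been used. Take a fresh layer $\Gamma_i$ and \emph{propose} the available pairs that lie in it. Discard each proposal that shares a port with another proposal, and add the rest with type $\sigma$. At the end, add the edges of $\Gamma$ inside the colour classes.

All rounds are legal, so the marking is sound. All marks lie in the support of $y$. Every pair on which we depart from $\Gamma$ lies in a piece of $\Gamma^+$, and whp there are $O_\eta(\Phi)$ pieces. So at each stage our graph extends to a close graph.

\step{Step 2: Constant models.}
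We claim that whp, at every stage, the copies of each piece and the unused ports with each label have constant models. If $\Phi=O(n)$, this holds by definition.

Otherwise, fix one of the boundedly many ways to assign types to the layers. Each decision about an edge of $\Gamma^+$ depends only on colours, layers and earlier decisions along boundedly long chains of pieces of $\Gamma^+$. These chains start at the edge, and consecutive pieces in them meet. There are boundedly many stages. So the status of a copy $\hat C$ is determined by boundedly long chains starting from $\hat C$. The union of $\hat C$ with such a chain is critical, unless $\hat C$ is one of the $o(\Phi)$ copies lying in a bounded-size subgraph with $c=0$. Thus Lemma~\ref{lem:local} applies.

\step{Step 3: The process succeeds.}
We show by induction that whp round $t$ ends with $(y(\sigma)+O(\eta_t))\Phi$ edges of each type $\sigma$ considered so far. By \eqref{eq:cons}, each piece $P$ in the first $t$ rounds then has $(y(P,\tau)+O(\eta_t))\Phi$ copies marked $\tau$.

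This has a useful consequence. Let $P\subseteq Q$ be pieces in the first $t$ rounds. There are $(y(Q)+O(\eta_t))\Phi$ copies of $Q$, and $(y(Q)+O(\eta_t))\Phi$ copies of $P$ whose mark contains $Q$. By soundness, the former inject into the latter. So all but $O(\eta_t\Phi)$ pieces $\hat P$ are \emph{complete}, meaning that they lie in a copy of $\mk(\hat P)^t$.

Assume the claim for round $t-1$. Then round $t$ starts with $(y(F,\theta)+O(\eta_{t-1}))\Phi$ ports with each label $(F,B,\theta)$. The types with this label have total weight $y(F,\theta)$, and we aim for a $(1-\eta_t)$-fraction of each. So $\Omega(\eta_t\Phi)$ ports with each relevant label stay unused, provided each batch adds $O(\gamma\Phi)$ edges.

Let $n_i$ be the current number of unused ports with label $\ell_i$. By Step 2 and Lemma~\ref{lem:avail}(1), the number of available pairs is $(u+o(1))\Phi/p$, where
\begin{equation}\label{eq:ulower}
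u=a(N)\,e^{-\bar\mu_\sigma+O(\eta_t)}\prod_i\frac{n_i}{a(C_i)\Phi}.
\end{equation}
Thus $u=O(1)$ and $u=\Omega_\eta(1)$, and whp there are $(\gamma u+o(1))\Phi$ proposals.

Two proposals that share a port lie in a subgraph of $\Gamma^+$ on at most $2k$ vertices, which is critical or has $c=0$, and which has two edges in the current layer. By Chebyshev's and Markov's inequalities, whp there are $O_\eta(\gamma^2\Phi)$ such subgraphs. So each batch adds $(1+O_\eta(\gamma))\gamma u\Phi$ edges. In particular, $M$ layers suffice. This completes the induction.

Call a run \emph{successful} if all the estimates above hold. By Lemma~\ref{lem:count}, the output $G$ of a successful run has at most $(t(y)+O(\eta_T))\E X_H$ rainbow copies of $H$. So $G$ has both properties in the proposition.

\step{Step 4: Comparing probabilities.}
We write $\zeta$ for quantities that tend to zero with our parameters. Fix a marked graph $G$ with $m_\sigma$ edges of each type $\sigma$, and put $m=\sum_\sigma m_\sigma$. Let $E$ be its set of non-neutral pairs over all rounds. Let $\pi$ be the probability that $\Gamma$ agrees with $G$ outside $E$. Then
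\[\Pr[\Gn(n,p)=G]=\pi p^m(1-p)^{|E|-m}.\]
For a successful output, Lemma~\ref{lem:avail}(2) gives $p|E|=(\Be_1+\zeta)\Phi$.

Index the batches by $h$, and let $u_h$ be the value of \eqref{eq:ulower} in batch $h$. Suppose that a successful batch adds a specified set of $m_h$ edges. These edges must be proposed, and at most $O_\eta(\gamma^2\Phi)$ other pairs may be. By Chernoff's bound, this has conditional probability at most $(\gamma p)^{m_h}e^{-(1-\zeta)m_h}$.

There are $e^{o(\Phi)}$ choices for the types and sizes of the batches. Given these, there are $\prod_\sigma m_\sigma!/\prod_hm_h!$ ways to assign the edges to batches. Since $m_h!\ge(m_h/e)^{m_h}$, the probability of a successful run with output $G$ is at most
\[e^{(\Be_0+\zeta)\Phi}\,\pi p^m\prod_\sigma m_\sigma!\ \max\prod_h(u_h\Phi)^{-m_h},\]
where the maximum is over successful runs with this output.

Now substitute \eqref{eq:ulower}. For each label $(F,B,\theta)$, the sum of $m_h\log(n_i/\Phi)$ over the batches that use it is a Riemann sum for $\Phi\int_0^{y(F,\theta)}\log u\,du$. It therefore equals $\Phi\,y(F,\theta)(\log y(F,\theta)-1)+\zeta\Phi$. By Lemma~\ref{lem:identity},
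\[\Pr[\Gn(n,p)=G]\ge e^{-(\Be(y)+\zeta)\Phi}\,\Pr[\text{the run is successful and outputs the marked graph }G].\]

Finally, the mark of a complete piece is determined by the unmarked graph. Only $O(\eta_T\Phi)$ of the $O(\Phi)$ rainbow pieces are incomplete. So each graph is output with at most $e^{\zeta\Phi}$ different markings. Summing over the outputs proves the proposition.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{thm:main}}
Let $y$ be a $k$-profile with $t(y)\le z$. The event in Proposition~\ref{prop:lower} is decreasing.

If $z=0$, use Lemma~\ref{lem:harris}(1) to forbid all pieces that are not rainbow, at a cost of $e^{-O(\Phi/k)}$. Since $t(y)=0$, the remaining graphs are $H$-free.

If $z>0$, then with probability at least $1/2$ there are $O(\E X_H/k)$ copies of $H$ that are not rainbow. By Harris' inequality, this event and the event in Proposition~\ref{prop:lower} (with $\eps=1/k$) are positively correlated. Then Lemma~\ref{lem:harris}(2) lowers the count from $(z+O(1/k))\E X_H$ to $L$, at a cost of $e^{-O_z(\Phi/k)}$.

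In both cases $\log\Pr[X_H\le L]\ge-(\Be(y)+O_z(1/k))\Phi$, and we let $k\to\infty$. The fact that $0<\Psi(z)<\infty$ follows from the estimate $\log\Pr[X_H\le L]=-\Theta(\Phi)$.\qed

\section{Simplifying the variational problem}\label{sec:special}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
All critical subgraphs of $H$ have the same number of edges, so no piece properly contains another. Every star has the form $(F,F)$, the conditions \eqref{eq:cons} are trivial, and $\Be(y)=\sum_Fa(F)g(\rho(F))$. Replacing $\rho$ by $\min(\rho,1)$ increases neither $\Be$ nor $t$.

A profile then defines step functions $w_F$, which we set to zero on cells with a repeated colour. Their constraint integral is $t(y)$, and
\[\sum_F\frac{c(F)}{|\mathrm{Aut}(F)|}\int g(w_F)=\Be(y)+O(1/k).\]
Also $\E X_F=(c(F)/|\mathrm{Aut}(F)|+o(1))\Phi$. This gives one inequality.

Conversely, let the $w_F$ be feasible. Set each to zero outside the Lebesgue density points of $\{w_F>0\}$. Sample $k$ independent uniform points of $[0,1]$, and define $\rho$ by evaluating the $w_F$ at these points. By the law of large numbers, $\Be(y)$ and $t(y)$ converge in probability to the corresponding integrals. If $z>0$, we first multiply the $w_F$ by $1-\delta$ to make the constraint strict. If $z=0$, then $t(y)=0$ exactly. Indeed, suppose the product of the $w_{M_i}$ were positive at some point. It would then be positive on most of a small cube around that point, so its integral would be positive.
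\end{proof}

To prove \eqref{eq:example}, note that in the stated range the only critical subgraphs of $H$ are its two diamonds. So the proof of Corollary~\ref{cor:generic} applies, with a single function $w$. Let $A$ and $B$ be the sets on which the marginals of $w$ at a degree-$3$ vertex and at a degree-$2$ vertex are positive. The constraint says that $A\cap B$ is null. So $w$ is supported on a set of measure $|A|^2|B|^2\le1/16$, and $\int g(w)\ge15/16$. Equality holds when $w$ is the indicator of $A^2\times B^2$ and $A,B$ are complementary halves of $[0,1]$.

\begin{proof}[Proof of Corollary~\ref{cor:diamond}]
Here $t(y)=0$ means that $y$ vanishes on diamonds. So the only stars with positive weight are $(e,e)$, $(e,\triangle)$ and $(\triangle,\triangle)$, where $e$ is an edge of a triangle $\triangle$. By \eqref{eq:cons}, $y(e,\triangle)=y(\triangle,\triangle)$. Write $y(e,e)=a(e)U(e)$ and $y(\triangle,\triangle)=a(\triangle)T(\triangle)$, where $U,T\ge0$ are unconstrained. Since $a(\triangle)=\beta^2a(e)/k$, we have
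\[\rho(e)=U(e)+\frac{\beta^2}k\sum_{\triangle\ni e}T(\triangle).\]
In $\Be(y)$, the term $y(\triangle)(\log y(\triangle)-1)$ has coefficient $3$ from the edges and $-2$ from the triangle. Hence
\[\Be(y)=\sum_ea(e)g(U(e))+\sum_\triangle a(\triangle)\Big(T(\triangle)\log T(\triangle)-T(\triangle)+\prod_{e\in\triangle}\rho(e)\Big).\]
We pass between profiles and functions by step functions and sampling, as in the previous proof. The result follows, since $\Phi\sum_ea(e)$ and $\Phi\sum_\triangle a(\triangle)$ are asymptotic to $p\binom n2$ and $(\beta^2/3)p\binom n2$ as $n\to\infty$ and then $k\to\infty$.
\end{proof}

\end{document}
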